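\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\1}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Finite time bubble towers in dimension six]{Finite time bubble towers and all radial type II blow-up rates for the six-dimensional energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all type II blow-up rates of radial solutions of the energy-critical heat equation in $\R^6$. Every such solution is a tower of $k\ge1$ bubbles of alternating signs standing on the ODE blow-up. For each $k$ there are two possible rates, and we construct solutions with both. When $k\ge2$ the blow-up is faster than any power of $T-t$.
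\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
We study \emph{finite time blow-up} for
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\R^n\times(0,T),\qquad u(\cdot,0)=u_0\in L^\infty(\R^n),
\end{equation}
when $n=6$ and $p$ is the Sobolev exponent $p_S=\frac{n+2}{n-2}=2$. The nonzero radial steady states are then, up to sign, the Aubin--Talenti bubbles
\[
U_\mu(x)=\mu^{-2}U(x/\mu),\qquad U(x)=(1+|x|^2/24)^{-2}.
\]

A blow-up at time $T$ is of type I if $(T-t)^{1/(p-1)}\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. Only type I occurs for $p<p_S$ \cite{GK2,GMS}. Above the Joseph--Lundgren exponent, Herrero and Vel\'azquez \cite{HV2} found type II solutions, and Mizoguchi \cite{Miz} classified the rates of radial nonnegative ones under further assumptions. For $p=p_S$, nonnegative solutions are of type I if they are radial \cite{MM} or if $n\ge7$ \cite{WW}. Filippas, Herrero and Vel\'azquez \cite{FHV} predicted sign-changing type II solutions for $3\le n\le6$; see \cite{dP3,Sch,dP5,Har5} for constructions with $n\le5$. For $n=6$ they predicted a single rate, which Harada corrected and established.

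\begin{theorem}[\cite{Har6}]\label{thm:H}
Let $n=6$, $p=2$. There is a radial solution of \eqref{eq} which behaves like $(T-t)^{-1}$ for $|x|\approx\sqrt{T-t}$ and like $-U_{\mu(t)}$ for $|x|\approx\mu(t)$, where $\mu(t)\sim(T-t)^{5/4}|\log(T-t)|^{-15/8}$.
\end{theorem}

Harada left open whether other rates exist in dimension six. His solution is unbounded in $\dot H^1$. For radial solutions that are bounded in $\dot H^1$, soliton resolution \cite{Ary} has led to the following picture.

\begin{theorem}[\cite{KM,JK,Kim}]\label{thm:K}
Let $p=p_S$ and let $u$ be a radial solution bounded in $\dot H^1$. If $n\ge6$, then $u$ is global. If $3\le n\le5$ and $u$ blows up in finite time, then it concentrates exactly one bubble.
\end{theorem}

This says nothing about the form of finite time singularities in $\R^6$. Towers of several bubbles are known in infinite time. They were built for $n\ge7$ by del Pino, Musso and Wei \cite{dPMW} as $t\to+\infty$ and by Sun, Wei and Zhang \cite{SWZ} as $t\to-\infty$. Jeong and Kim \cite{JK} constructed and classified the global radial towers for $n=6$.

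Two questions remain. Can a tower form in \emph{finite} time, and what are the possible blow-up rates in dimension six? We answer both for radial solutions, with no assumption on the energy. From now on $n=6$ and $p=2$.

\begin{theorem}\label{thm:class}
Let $u$ be a radial solution of \eqref{eq} with type II blow-up at $T<\infty$. There exist an integer $k\ge1$, $\nu\in\{0,1\}$, $c>0$ and positive functions $\mu_1,\dots,\mu_k$ such that, after replacing $u$ by $-u$ if necessary,
\begin{equation}\label{profile}
u(x,t)=\frac1{T-t}+\sum_{j=1}^k(-1)^jU_{\mu_j(t)}(x)+o(1)\Big(\frac1{T-t}+\sum_{j=1}^kU_{\mu_j(t)}(x)\Big)
\end{equation}
as $t\to T$, uniformly for bounded $|x|/\sqrt{T-t}$. Moreover $\|u(t)\|_{L^\infty}\sim\mu_k^{-2}$ and
\begin{gather}
\mu_1\sim c\,(T-t)^{5/4}|\log(T-t)|^{-15\nu/8},\label{rate1}\\
\log\frac1{\mu_2}\sim\frac56\,\frac{T-t}{\mu_1^2}\quad(k\ge2),\qquad
\log\frac1{\mu_j}\sim\frac12\,\frac{\mu_{j-2}^2}{\mu_{j-1}^2}\quad(3\le j\le k).\label{ratej}
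\end{gather}
\end{theorem}

\begin{theorem}\label{thm:exist}
Every pair $(k,\nu)$ with $k\ge1$ and $\nu\in\{0,1\}$ occurs for some radial $u_0\in H^1\cap L^\infty(\R^6)$.
\end{theorem}

Theorem \ref{thm:H} is the case $(k,\nu)=(1,1)$. The case $(1,0)$ has the pure power rate $\|u(t)\|_{L^\infty}\approx(T-t)^{-5/2}$. For $k\ge2$ we obtain
\[
\underbrace{\log\cdots\log}_{k-1}\|u(t)\|_{L^\infty}\sim\frac5{3c^2}\,(T-t)^{-3/2}|\log(T-t)|^{15\nu/4}.
\]
We know of no earlier example for \eqref{eq}, with any $n$ and $p$, of a finite time bubble tower or of blow-up faster than every power. Finite time towers for wave maps were constructed in \cite{JKr,KP}. Non-radial solutions are not treated here.

\subsection{Sketch of the proof}
We start from the mechanism of \cite{SWZ,dPMW}. Each bubble sees the next larger one as a constant, and orthogonality to the scaling mode gives $\mu_j\dot\mu_j=\pm c_*(\mu_j/\mu_{j-1})^{(n-2)/2}$. For $n=6$ and opposite signs this becomes
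\begin{equation}\label{formal}
\frac{\dot\mu_j}{\mu_j}=-\frac54\,\frac1{\mu_{j-1}^2},
\end{equation}
a law which \cite{JK} proves in integrated form for global solutions. Now the ODE solution $(T-t)^{-1}$ acts like a bubble of scale $\mu_0=\sqrt{T-t}$. With this choice of $\mu_0$, all the scales in \eqref{formal} vanish exactly at time $T$.

The main step is a local form of \eqref{formal}, valid for a tower of any height over any bounded background. As in \cite{SWZ}, we combine pointwise weights in the necks with a Liouville theorem for ancient solutions of the inner problem. The scale equation is read off from a Pohozaev identity, an idea used for positive solutions in \cite{WW}. We argue by induction on the height: the law for $\mu_2$ makes the inner bubbles exponentially small, so that they do not affect $\mu_1$.

The background feels the tower only as a small point source. Adapting the analysis of type I blow-up in \cite{FK,HV1}, we find that its neutral mode is either dominant ($\nu=1$) or exponentially small ($\nu=0$). For existence we use a shooting argument in the manner of \cite{BK,MZ}. We first modify the equation far from the origin to prevent an earlier blow-up there, and then show that the modification is eventually inactive.

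Section \ref{sec:lin} contains the linear tools. Sections \ref{sec:in} and \ref{sec:out} treat the inner and outer problems. The two theorems are proved in Sections \ref{sec:class} and \ref{sec:exist}. Two lemmas that follow by known methods are proved in the appendices.

\subsection{Notations}
We write $a\lesssim b$ for $a\le Cb$, $a\approx b$ for two-sided bounds, and $a\sim b$ for $a/b\to1$. The letter $r$ is the modulus of the current space variable. Let $\Lambda=2+r\partial_r$ and $L=\Delta+2U$. Then
\begin{equation}\label{const}
U=576r^{-4}+O(r^{-6}),\qquad\int_0^\infty U^2r^5dr=2304,\qquad\int_0^\infty(\Lambda U)^2r^5dr=\tfrac45\cdot4608.
\end{equation}
On radial $L^2$ functions, $L$ has a simple eigenvalue $e_0>0$ with a positive, exponentially decaying eigenfunction $Y$. The rest of its spectrum is $(-\infty,0]$, and its kernel is spanned by $\Lambda U$; see \cite{DM}. We fix a smooth radial $Z\ge0$, $Z\not\equiv0$, supported in $\{1<r<2\}$, where $\Lambda U>0$.

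The self-similar variables are $y=x/\sqrt{T-t}$, $s=-\log(T-t)$ and $w=(T-t)u$, so that
\begin{equation}\label{ss}
w_s=\cA w-w+|w|w,\qquad\cA=\Delta-\tfrac12y\cdot\nabla.
\end{equation}
We set $\mu_0=\sqrt{T-t}$, $\lambda_j=\mu_j/\mu_{j-1}$, $\ell_j=\mu_j/\mu_0$ and $\ell=\ell_1$. The symbols $\|\cdot\|_q$ and $\langle\cdot,\cdot\rangle$ refer to the measure $d\gamma=(4\pi)^{-3}e^{-|y|^2/4}dy$, while $\|\cdot\|_{L^q}$ refers to Lebesgue measure.

\section{The linear equations}\label{sec:lin}
\subsection{A barrier for the necks}
\begin{lemma}\label{lem:bar}
Let $u$ be a classical radial solution near $\bar B_{r_0}\times[t_0,t_1]$, with $t_1-t_0\le2$, and let $q=u$ or $q=u_t$. Let $\mu(t)\ge0$ satisfy $|\dot\mu|\le\mu/(2r_0^2)$. Suppose that $|q|\le Ar^{-4}$ everywhere, and that $|q|\le A\mu^{3/2}r^{-7/2}$ wherever $r^2|u|\ge\frac14$. Then
\[
|q|\le C(r_0)A\big(\mu^{3/2}r^{-7/2}+(t-t_0)^{-7/4}r^{-1/2}\big).
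\]
In particular, if $r^2|u|<\frac14$ in $B_1\times(-1,0)$, then $|u|\le C$ in $B_{1/2}\times(-\frac12,0)$.
\end{lemma}

\begin{proof}
Let $P(r,t)\lesssim t^{-7/4}$ solve the heat equation in $\R^5$ with datum $r^{-7/2}$, and put
\[
\Gamma=\mu^{3/2}r^{-7/2}+r^{-1/2}\big(r_0^{-7/2}+P(r,t-t_0)\big).
\]
The functions $r^{-7/2}$, $r^{-1/2}$ and $r^{-1/2}P$ solve $f_t=\Delta f+\frac74r^{-2}f$ in $\R^6\setminus\{0\}$. Hence $\Gamma_t-\Delta\Gamma\ge r^{-2}\Gamma$. We have $|q|\le A\Gamma$ on the parabolic boundary, near $r=0$, and wherever $r^2|u|\ge\frac14$. At all other points $|q_t-\Delta q|\le2|u||q|\le\frac12r^{-2}|q|$. So there is no first point at which $|q|=2A\Gamma$.

For the last claim take $\mu=0$. Then $u^2\lesssim r^{-1}\in L^4_{\rm loc}$, and linear parabolic estimates bound $u$.
\end{proof}

\subsection{Ancient solutions of the linearized equation}
\begin{lemma}\label{lem:liou}
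Consider radial functions on $\R^6\setminus\{0\}$.
\begin{enumerate}
\item If $\zeta_\tau=L\zeta$ and $|\zeta|\lesssim r^{-7/2}$ for all $\tau\in\R$, then $\zeta$ is a constant multiple of $\Lambda U$.
\item Suppose that $\phi_\tau=L\phi+\beta(\tau)\Lambda U$ for $\tau\le0$, with $\beta$ bounded, $|\phi|\lesssim r^{-2}$ and $\int\phi Y=\int\phi Z=0$. Then $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Singularities of order $o(r^{-4})$ are removable, so both functions are smooth in space and uniformly bounded.

(1) The function $\zeta$ is bounded in $L^2$, and $\int\zeta Y=Ce^{e_0\tau}$ must vanish. In $\zeta(\tau)=e^{(\tau-\sigma)L}\zeta(\sigma)$ let $\sigma\to-\infty$. The spectral projection of $\zeta(\tau)$ on $(-\infty,-\epsilon]$ is then zero for each $\epsilon>0$. Thus $\zeta(\tau)\in\ker L$.

(2) Fix $\tau$. The function $\phi(\sigma)+\Lambda U\int_\sigma^\tau\beta$ solves the homogeneous equation. It is $O(R^{-2})$ for $r\approx R\ge1$ and $0\le\tau-\sigma\le R^2$. Interior estimates give $|L\phi|\lesssim(1+r)^{-4}$. So $L\phi$ is an ancient solution of the homogeneous equation, bounded in $L^2$ and orthogonal to $Y$. As in (1), $L\phi=c\Lambda U$. Testing with $\Lambda U$ cut off at radius $R$ gives $c=O(R^{-2})$. Hence $L\phi=0$, so $\phi(\tau)$ is a multiple of $\Lambda U$, and $\int\phi Z=0$ forces $\phi=0$.
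\end{proof}

\section{The inner problem}\label{sec:in}
Let $u$ be a classical radial solution in $Q=B_1\times(-1,1)$, and let $b$ be a radial function on $Q$ with $|b|+|\nabla b|\le A$. We call $u$ a \emph{$\delta$-tower of height $k$ over $b$} if there are signs $\iota_j$ and positive $C^1$ functions $\mu_j(t)$ such that, in $Q$,
\[
\mu_1^2\le\delta,\qquad\mu_j^2\le\delta\mu_{j-1}^2\quad(2\le j\le k),\qquad r^2\Big|u-b-\sum_{j=1}^k\iota_jU_{\mu_j}\Big|\le\delta,
\]
and
\begin{equation}\label{orth}
\int\phi_jZ\,dz=0,\qquad\text{where }\phi_j(z,t)=\iota_j\mu_j^2u(\mu_jz,t)-U(z).
\end{equation}
Since $\int\Lambda U\,Z>0$, the implicit function theorem allows us to arrange \eqref{orth} by changing the scales by factors $1+O(\delta)$. We have
\begin{equation}\label{phieq}
\mu_j^2\partial_t\phi_j=L\phi_j+\mu_j\dot\mu_j\Lambda(U+\phi_j)+O(\phi_j^2).
\end{equation}
Testing with $Z$ gives
\begin{equation}\label{rough}
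|\mu_j\dot\mu_j|\lesssim\sup_{1\le|z|\le2}|\phi_j|\lesssim\delta.
\end{equation}

\begin{prop}\label{prop:in}
Given $k$ and $A$, there is $C>0$, and for each $\epsilon>0$ there is $\delta>0$, such that every $\delta$-tower has the following properties for $|t|\le\frac12$. Here $\mu=\mu_1$.
\begin{enumerate}
\item[(a)] $|\dot\mu/\mu-\frac54\iota_1b(0,t)|\le\epsilon$.
\item[(b)] $|u-b-\iota_1U_\mu|\le\epsilon(1+U_\mu)$ for $\mu\le r\le\frac12$.
\item[(c)] $|u_t|\le C(\mu^{3/2}r^{-7/2}+r^{-1/2})$ for $r\le\frac12$.
\item[(d)] If $\rho(t)$ is continuous and $\mu^{1/4}\le\rho\le\frac12$, then
\[
\Big|\log\frac{\mu(t)}{\mu(0)}-\frac54\iota_1\int_0^tu(\rho(t'),t')\,dt'\Big|\le C\big(\mu(0)^{1/80}+\sup\rho\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $k$ and assume $\iota_1=1$. It suffices to take a sequence of towers with $\delta\to0$, and to prove (a), (b) with $\epsilon=o(1)$ and (c), (d) with a constant that is uniform along the sequence. We omit the index of the sequence.

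Interior estimates give $r^2|u|+r^3|u_r|+r^4|u_t|\lesssim1$ for $r,|t|\le0.9$. By \eqref{rough} they also give, uniformly for $|t|\le0.9$,
\begin{equation}\label{conv}
\mu(t)^2u\big(\mu(t)z,t+\mu(t)^2\tau\big)\to U(z)\quad\text{in }C^{2,1}_{\rm loc}\big((\R^6\setminus\{0\})\times\R\big).
\end{equation}
Fix $R_0\ge2$ and $r_0>0$ such that every point with $r\le r_0$ and $r^2|u|\ge\frac14$ lies in one of the annuli $D_j=\{\mu_j/R_0\le r\le R_0\mu_j\}$. Let $M(t)=\mu^2\max_{D_1}|u_t|$. Until the last step we assume
\begin{equation}\label{Mbd}
M(t)\lesssim1\quad\text{for }|t|\le0.8.
\end{equation}
Differentiating \eqref{orth} gives
\begin{equation}\label{dorth}
\frac{\dot\mu}\mu\int\Lambda(U+\phi_1)Z=-\int\mu^2u_t(\mu z,t)Z(z)\,dz.
\end{equation}
Hence $|\dot\mu|\lesssim\mu$ and $\mu(t)\approx\mu(0)$ for $|t|\le0.8$.

$\bullet$ \emph{The inner bubbles are negligible.} Let $k\ge2$. Around any time $|t|\le0.8$, the rescaled function in \eqref{conv} is a $C\delta$-tower of height $k-1$ over $U$. The induction hypothesis gives
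\[
\mu^2\dot\mu_2/\mu_2=\tfrac54\iota_2+o(1),\qquad
|u_t|\lesssim\mu^{-2}\mu_2^{3/2}r^{-7/2}+\mu^{-7/2}r^{-1/2}\quad(r\le\mu/2).
\]
So $\log\mu_2$ is negative and monotone on $[-0.8,0.8]$, with slope at least $\mu^{-2}$ in modulus. For either sign $\iota_2$ it follows that $\mu_2\le e^{-c/\mu^2}$ on $[-0.7,0.7]$. There we get $|u_t|\le\mu^{3/2}r^{-7/2}$ on $D_2\cup\dots\cup D_k$.

For any $k\ge1$, \eqref{Mbd} gives $|u_t|\lesssim\mu^{3/2}r^{-7/2}$ on $D_1$. Also $|u|\lesssim r^{-2}\lesssim\mu^{3/2}r^{-7/2}$ on every $D_j$. After decreasing $r_0$, Lemma \ref{lem:bar} yields
\begin{equation}\label{pt}
|u|+|u_t|\lesssim\mu^{3/2}r^{-7/2}+r^{-1/2}\quad\text{for }r\le\tfrac12,\ |t|\le0.6.
\end{equation}
This proves (c).

$\bullet$ \emph{The core.} Let $r=\mu e^\xi$, $V(\xi,t)=r^2u$ and $V_0(\xi)=r^2U_\mu$. Then
\[
V_{\xi\xi}=4V-|V|V+r^4u_t,
\]
and we have the Pohozaev identity
\begin{equation}\label{poh}
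H(r):=\tfrac12V_\xi^2-2V^2+\tfrac13|V|^3=\int_0^ru_t\,\Lambda u\,r'^5dr'.
\end{equation}
The same expression vanishes for $V_0$. By \eqref{orth}, $V=V_0$ at some $\xi_0\in(0,\log2)$. At this point $H=O(\mu^2)$ by \eqref{pt} and $|\Lambda u|\lesssim r^{-2}$, and $V_\xi\gtrsim1$ by \eqref{conv}. Hence $V_\xi=V_0'+O(\mu^2)$ at $\xi_0$.

Set $R=\mu(0)^{-1/40}$ and $I=[-\log R,\log R]$. On $I$ we have $|V|\le7$ and $r^4|u_t|\lesssim\mu^{3/2}$. The map $V\mapsto4V-|V|V$ is $10$-Lipschitz on $[-7,7]$, so Gronwall's lemma gives
\begin{equation}\label{core}
|V-V_0|+|V_\xi-V_0'|\lesssim\mu^{3/2}R^{10}\lesssim\mu\quad\text{on }I.
\end{equation}

$\bullet$ \emph{The neck.} Write $r^5u_r=\int_0^r(u_t-|u|u)r'^5dr'$. To estimate $|u|u$, use $|u|\lesssim r^{-2}$ below $\mu/R$, \eqref{core} on $[\mu/R,R\mu]$, and \eqref{pt} above $R\mu$. With \eqref{const} we obtain, for $R\mu\le r\le\rho\le\frac12$,
\begin{align}
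u_r&=-\big(2304+O(R^{-1})\big)\mu^2r^{-5}+O(1+\mu^{3/2}r^{-5/2}),\notag\\
u(r)&=u(\rho)+\big(576+O(R^{-1})\big)\mu^2r^{-4}+O(\rho+R^{-1}+\mu^2\rho^{-4}).\label{neck}
\end{align}
For fixed $\rho$ we have $u=b+o(1)$ on $\{r\ge\rho\}$. Taking $\rho$ small, we deduce (b) from \eqref{core} and \eqref{neck}.

Now let $\rho\ge\mu^{1/4}$. At $r=\sqrt\mu$ we have $ru_r=-2304+O(R^{-1})$ and $u=576+u(\rho)+O(\rho+R^{-1})$, and $u(\rho)$ is bounded. Since $H=r^5u_r(2u+\frac12ru_r)+\frac13r^6|u|^3$, it follows that
\[
\mu^{-2}H(\sqrt\mu)=-4608\,u(\rho)+O(\rho+R^{-1}).
\]
In the integral \eqref{poh}, the range $r\le\mu/R$ contributes $O(\mu^2R^{-1/2})$. The range $R\mu\le r\le\sqrt\mu$, where $|\Lambda u|\lesssim\mu^2r^{-4}$, contributes $O(\mu^2R^{-3/2})$. On $I$ we have $r^2|u_t|\lesssim e^{-3\xi/2}$ and \eqref{core}. Therefore
\begin{equation}\label{key}
\int_Ir^2u_t\,V_0'\,e^{2\xi}d\xi=-4608\,u(\rho,t)+O(\rho+R^{-1/2}).
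\end{equation}

$\bullet$ \emph{The scale equation.} Insert $r^2u_t=V_t-(\dot\mu/\mu)V_\xi$. By \eqref{const} and \eqref{core}, the left side of \eqref{key} equals
\[
\frac d{dt}\int_I(V-V_0)V_0'e^{2\xi}d\xi-\frac45\cdot4608\,\frac{\dot\mu}\mu+O(R^{-1}).
\]
The integral here is $O(\mu\log R)$, so integration in time gives (d).

Next take any sequence of times $|t|\le\frac12$ along which $\dot\mu/\mu\to\beta$. By \eqref{conv} and \eqref{pt}, a subsequence of $\mu(t)^2u_t(\mu(t)z,t+\mu(t)^2\tau)$ converges, locally uniformly for $z\ne0$, to a function $\zeta$ as in Lemma \ref{lem:liou}(1). By \eqref{dorth}, $\zeta=-\beta\Lambda U$. Pass to the limit in \eqref{key} by dominated convergence with $\rho$ fixed, and then let $\rho\to0$. We get $\beta=\frac54\lim b(0,t)$. This proves (a), and it also shows that
\begin{equation}\label{Msmall}
M(t)\le C|b(0,t)|+o(1)\quad\text{for }|t|\le\tfrac12.
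\end{equation}

$\bullet$ \emph{Proof of \eqref{Mbd}.} Suppose that it fails. Along a subsequence, the maximum of $(0.9-|t|)M(t)$ on $[-0.9,0.9]$ tends to infinity. Let it be attained at $t_*$, and put $\rho=M(t_*)^{-1/2}\to0$. Then $M\le2\rho^{-2}$ for $|t-t_*|\le\rho^2$. By \eqref{conv}, $\mu(t_*)^2/\rho^2=\mu^2M(t_*)\to0$. In view of \eqref{rough}, the function $\rho^2u(\rho x,t_*+\rho^2t)$ is an $o(1)$-tower of height $k$ over a background tending to zero. It satisfies \eqref{Mbd} and has $M(0)=1$. This contradicts \eqref{Msmall}.
\end{proof}

\section{The outer problem}\label{sec:out}
\subsection{Linear estimates}
The operator $\cL=\cA+1$ has radial eigenvalues $1,0,-1,\dots$. Its first two eigenfunctions are $1$ and $h=r^2-12$, and $\langle h^2,h\rangle=8\langle h,h\rangle$. We use Mehler's formula
\[
e^{\tau\cA}f(y)=\big(e^{(1-e^{-\tau})\Delta}f\big)(e^{-\tau/2}y)
\]
and Nelson's inequality \cite{Nel}: $\|e^{\tau\cA}f\|_{q'}\le\|f\|_q$ if $q>1$ and $q'-1\le e^\tau(q-1)$.

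Let $0\le\bar w\le\frac32$. Let $v$ be radial, bounded on compact time intervals, and satisfy
\begin{equation}\label{veq}
v_s=\cL v+F,\qquad|F|\lesssim|\bar w-1||v|+v^2,\qquad s\ge s_0.
\end{equation}
This holds for $v=\bar w-w$ if $\bar w$ and $w$ solve \eqref{ss}. Decompose $v=\alpha_0+\alpha_1h+v^\perp$ orthogonally, and set
\[
N(s)=\|v(s)\|_{4/3},\qquad\|F\|_*=\inf_{F=F_1+F_2}\big(\|F_1\|_{L^1}+\|F_2\|_2\big).
\]
For $\tau\le1$, $e^{\tau\cA}$ maps $L^1$ to $L^{4/3}$ with norm $O(\tau^{-3/4})$. Also $\|e^{3\cA}f\|_2\lesssim\min\{\|f\|_{L^1},\|f\|_{4/3}\}$. With the spectral gap these facts give
\begin{equation}\label{modes}
\begin{gathered}
|\dot\alpha_0-\alpha_0|+|\dot\alpha_1|\lesssim\|F\|_*,\\
\|v^\perp(s)\|_{4/3}\lesssim e^{s_0-s}N(s_0)+\int_{s_0}^s\big(1+(s-\sigma)^{-3/4}\big)e^{\sigma-s}\|F(\sigma)\|_*\,d\sigma.
\end{gathered}
\end{equation}
Fix $K\ge1$. The effect of the bubbles is measured by
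\[
\Omega(s)=\{|v(\cdot,s)|>K\},\qquad m(s)=\sup_{\max\{s_0,s-3\}\le\sigma\le s}\int_{\Omega(\sigma)}v^2dy.
\]

\begin{lemma}\label{lem:out}
For $s\ge s_0+3$ we have $|v(s)|\le v_1+v_2$, where $v_1,v_2\ge0$ and
\[
\|v_1\|_6+\|v_1\|_{L^\infty(B_5)}\lesssim N(s-3),\qquad\|v_2\|_{L^1}+\|v_2\|_{L^{4/3}}\lesssim m(s).
\]
If $\Omega(\sigma)\subset B_{|y|/10}$ for $s-3\le\sigma\le s$, then $v_2(y)\lesssim m(s)|y|^{-4}$. Moreover
\begin{equation}\label{Fest}
\|F(s)\|_*\lesssim\|\bar w-1\|_4N(s-3)+N(s-3)^2+m(s).
\end{equation}
\end{lemma}

\begin{proof}
Since $|v|_s\le\cA|v|+C|v|+Cv^2\1_\Omega$, we may take
\[
v_1=Ce^{3\cA}|v(s-3)|,\qquad v_2=C\int_{s-3}^se^{(s-\sigma)\cA}(v^2\1_\Omega)(\sigma)\,d\sigma.
\]
Their bounds follow from the formulas of Mehler and Nelson. Outside $\Omega$ we have $|F|\lesssim|\bar w-1|v_1+v_1^2+v_2$, which gives \eqref{Fest}.
\end{proof}

\subsection{The two behaviors of the background}
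\begin{prop}\label{prop:out}
Let $w$ be a radial solution of \eqref{ss} for large $s$, bounded on compact time intervals. Suppose that $w\to1$ pointwise for $y\ne0$, and that
\begin{equation}\label{wbd}
|w|\lesssim1+\min\{r^{-2},\ell^2r^{-4}\}
\end{equation}
with $0\le\ell(s)\lesssim e^{-s/5}$. Then $v=1-w$ satisfies one of the following:
\[
\nu=0:\quad\|v\|_{4/3}\lesssim e^{-s/20};\qquad\qquad\nu=1:\quad\Big\|v-\frac h{8s}\Big\|_{4/3}\lesssim\frac{\log s}{s^2}.
\]
In both cases $w(e^{-s/20},s)=1+\frac{3\nu}{2s}+O(s^{-2}\log s)$.
\end{prop}

\begin{proof}
Take $\bar w=1$ and put $\rho(s)=e^{-s/20}$. For $K$ large, \eqref{wbd} gives $\Omega\subset B_{\sqrt\ell}$ and $\int_\Omega v^2dy\lesssim\ell^2$. Thus $m\lesssim\rho^8$. Also $N\to0$ by dominated convergence. Define
\[
X(s)=\sup_{\sigma\ge s_0}e^{-|s-\sigma|/20}\big(N(\sigma)+\rho(\sigma)\big).
\]
Then $X\to0$ and $X(\sigma)\le e^{|s-\sigma|/20}X(s)$. By \eqref{Fest}, $\|F\|_*\lesssim X^2$. Using \eqref{modes}, and integrating the equation for $\alpha_0$ from $+\infty$, we get
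\begin{equation}\label{X2}
\|v-\alpha_1h\|_{4/3}+|\dot\alpha_1|\lesssim X^2.
\end{equation}
Consequently, for $s,\sigma\ge s_1$,
\[
N(\sigma)\lesssim|\alpha_1(s)|+\Big|\int_s^\sigma X^2\Big|+X(\sigma)^2\lesssim|\alpha_1(s)|+e^{|s-\sigma|/20}X(s)\sup_{[s_1,\infty)}X.
\]
Choosing $s_1$ large and taking the supremum in $\sigma$, we obtain $X\lesssim|\alpha_1|+\rho$.

$\bullet$ \emph{The neutral mode.} Where $|v|\le1$ we have $F=-v^2$ and
\[
|v^2-\alpha_1^2h^2|\le|v-\alpha_1h|(v_1+|\alpha_1h|)+(1+|h|)v_2.
\]
The set $\{|v|>1\}$ has $\gamma$-measure $O(X^6+m)=O(X^6)$, and on it $|F|\lesssim1+v^2\1_\Omega$. H\"older's inequality now gives $\langle F+\alpha_1^2h^2,h\rangle=O(X^3)$, that is,
\[
\dot\alpha_1=-8\alpha_1^2+O(X^3).
\]
If $|\alpha_1|\le\rho$ for all large $s$, then $X\lesssim\rho$, which is the case $\nu=0$. Otherwise $|\alpha_1|>\rho$ at arbitrarily large times. While this inequality holds we have $|\dot\alpha_1|\lesssim\alpha_1^2=o(|\alpha_1|)$, so it persists. Then $(1/\alpha_1)_s=8+O(\alpha_1)$, whence $\alpha_1=\frac1{8s}+O(s^{-2}\log s)$ and $X\lesssim1/s$. This is the case $\nu=1$.

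$\bullet$ \emph{The value at $r=\rho(s)$.} Apply Duhamel's formula on $[s-1,s]$. By \eqref{X2}, the linear term is $\alpha_1(s)h(0)+O(X^2)$. We split the source into three parts. On $B_{\rho/10}$, \eqref{wbd} gives $\|F\|_{L^1}\lesssim\rho^6$, which contributes $O(\rho^6\rho^{-4})$. On $B_1\setminus B_{\rho/10}$, Lemma \ref{lem:out} gives $|v|\lesssim X+m\rho^{-4}\lesssim X$, so $|F|\lesssim X^2$. For $|y'|\ge1$ the Mehler kernel is $O(e^{-|y'|^2/4})$, so this part contributes $O(\|F\|_*)$. Altogether $v(\rho,s)=-12\alpha_1+O(X^2)$.
\end{proof}

\section{Classification of the blow-up rates}\label{sec:class}
The following decomposition is proved in Appendix \ref{app:A}. For solutions bounded in $\dot H^1$, compare \cite{Ary}.

\begin{lemma}\label{lem:dec}
Let $u$ be a radial solution of \eqref{eq} on $(0,T)$, $T<\infty$. Then $|w|\lesssim1+r^{-2}$ for large $s$. There are $\iota_0\in\{0,\pm1\}$, $k\ge0$, signs $\iota_1,\dots,\iota_k$ and $C^1$ scales satisfying \eqref{orth}, such that $\lambda_j\to0$ and, for every $R$,
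\[
\sup_{r\le R}r^2\Big|w-\iota_0-\sum_{j=1}^k\iota_jU_{\ell_j}\Big|\to0\quad\text{as }s\to\infty.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $k=0$, Lemma \ref{lem:bar} bounds $w$ near the origin, and the blow-up is of type I. So $k\ge1$. Rescale $u$ by the factor $\mu_{j-1}(t)/2$ around a time $t$ close to $T$. The result is an $o(1)$-tower of height $k-j+1$. Its background is the rescaling of $\iota_0/(T-t)$ if $j=1$, and of $\iota_{j-1}U_{\mu_{j-1}(t)}$ if $j\ge2$. Proposition \ref{prop:in}(a) gives
\begin{equation}\label{law}
\mu_{j-1}^2\frac{\dot\mu_j}{\mu_j}=\frac54\iota_{j-1}\iota_j+o(1),\qquad1\le j\le k.
\end{equation}
We have $\mu_0\dot\mu_0=-\frac12$, and $\mu_j\dot\mu_j\to0$ for $j\ge1$ by \eqref{rough}. So $\lambda_j$ is eventually increasing unless $\iota_{j-1}\iota_j=-1$. Since $\lambda_j\to0$, we conclude that $\iota_0\ne0$ and that the signs alternate. We may assume $\iota_j=(-1)^j$.

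Proposition \ref{prop:in}(b) gives \eqref{profile} for $\mu_j\le|x|\le\mu_{j-1}/4$, and Lemma \ref{lem:dec} gives it for $|x|\approx\mu_j$, $0\le j\le k$. By Lemma \ref{lem:bar} and interior estimates, $\phi_k\to0$ uniformly on $B_1$. This proves \eqref{profile}, the bound \eqref{wbd}, and $\|u\|_{L^\infty}\sim\mu_k^{-2}$.

By \eqref{law}, $\ell=e^{-s/4+o(s)}$. Hence Proposition \ref{prop:out} applies, and $\ell^{1/4}=o(e^{-s/20})$. Regard $\mu_1$ as a function of $s$. Proposition \ref{prop:in}(d) gives, for some $\theta>0$ and all $0\le\tau\le\frac1{10}$,
\[
\log\frac{\mu_1(s+\tau)}{\mu_1(s)}=-\frac54\int_s^{s+\tau}w(e^{-\sigma/20},\sigma)\,d\sigma+O(e^{-\theta s}).
\]
Summing, we see that $\log\mu_1+\frac54s+\frac{15\nu}8\log s$ converges. This is \eqref{rate1}. Finally, for $j\ge2$, \eqref{law} implies
\[
\frac d{dt}\log\frac1{\mu_j}=\frac{5/4+o(1)}{\mu_{j-1}^2},\qquad
\frac d{dt}\frac{\mu_{j-2}^2}{\mu_{j-1}^2}=\frac{5/2+2\mu_{j-2}\dot\mu_{j-2}+o(1)}{\mu_{j-1}^2},
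\]
and \eqref{ratej} follows from l'H\^opital's rule.
\end{proof}

\section{The shooting argument}\label{sec:exist}
\subsection{The ansatz}
Fix $k\ge1$ and put $\iota_j=(-1)^j$. If $\nu=0$ let $\bar w\equiv1$. If $\nu=1$ let $\bar w$ be given by the next lemma, which is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:ref}
Equation \eqref{ss} has a bounded, positive, radially nonincreasing solution $\bar w$ such that $\bar w\to1$ locally uniformly and, for large $s$,
\[
\bar w(0,s)\ge1,\qquad\bar w(5,s)\le1-c/s,\qquad\|1-\bar w\|_{4/3}\approx1/s.
\]
\end{lemma}

Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,2]$ and $\chi=1$ on $[3,\infty)$. We first solve the modified equation
\begin{equation}\label{mod}
w_s=\cA w-w+\big(1-\chi(r-2)\chi(w)\big)|w|w,\qquad s\ge s_0.
\end{equation}
It differs from \eqref{ss} only where $r>4$ and $w>2$. We choose $s_0$ large, then $\eta$ small, then $\delta$ small. In particular $\bar w\le\frac32$ everywhere and $\bar w\ge\frac12$ on $B_5$. The function $v=\bar w-w$ satisfies \eqref{veq}, and we keep the notation of Section \ref{sec:out}.

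Let $\psi_1,\psi_2\ge0$ be nonzero smooth radial functions supported in $\{1<r<2\}$ and $\{2<r<3\}$ respectively. Let $\chi_j=\chi(r/\delta^{3j+1})(1-\chi(r/\delta^{3j-1}))$. For $q\in\R^{k+2}$ with $|q|\lesssim\eta\delta$ we take
\begin{equation}\label{data}
w(s_0)=(1-\chi(\delta r))\bar w(s_0)+\sum_{j=1}^k(-1)^j(1+q_j)\chi_jU_{\delta^{3j}}+q_{k+1}\psi_1+q_{k+2}\psi_2.
\end{equation}
The scales are defined by \eqref{orth} and continuity, starting from $\ell_j(s_0)=\delta^{3j}(1+O(\eta\delta))$. Put
\[
g=w-\bar w-\sum_{j=1}^k(-1)^jU_{\ell_j},\qquad a_j=\int\phi_jY,\qquad\omega(s)=\eta\delta e^{-(s-s_0)/4}.
\]
Then $r^2|g(s_0)|\lesssim\eta\delta$ on $B_5$. With $s'=\max\{s-1,s_0\}$, define
\[
\Theta(s)=\Big(\frac{a_1(s)}{\eta\delta},\dots,\frac{a_k(s)}{\eta\delta},\frac{\alpha_0(s')}{\omega(s-1)},\frac{\alpha_1(s')}{\omega(s-1)}\Big).
\]
The delay is needed because Proposition \ref{prop:in} only applies at interior times. We say that $w$ is \emph{trapped} on a time interval if there $|\Theta|_\infty\le1$ and
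\begin{equation}\label{trap}
\max_j\lambda_j^2\le\delta,\qquad\sup_{B_5}r^2|g|\le\delta.
\end{equation}

\subsection{Estimates for trapped solutions}
\begin{prop}\label{prop:trap}
Suppose that $w$ is trapped on $[s_0,S)$, $S<\infty$. Then $w$ extends beyond $S$, and \eqref{trap} holds on $[s_0,S]$ with $\delta/2$ in place of $\delta$. If a component of $\Theta$ has modulus $1$ at a time in $[s_0,S]$, then its modulus has positive right derivative at that time. Moreover $N(s)+|v(5,s)|\lesssim\omega(s)$ for $s\le S-1$.
\end{prop}

\begin{proof}
Here $o(1)$ refers to $\delta\to0$ and is uniform in $q$ and $S$. The maximum principle gives $0\le w\le3$ for $r\ge5$.

$\bullet$ \emph{The scales.} Let $\sigma_j=\int\mu_{j-1}^{-2}dt$, so that $\sigma_1=s$. By \eqref{rough}, $|d\lambda_j^2/d\sigma_j|\lesssim\delta$. Fix $\tau\in(0,1]$, and consider a time at $\sigma_j$-distance at least $\tau$ from both ends of the interval. Proposition \ref{prop:in}(a), applied at the scale $\frac12\sqrt\tau\mu_{j-1}$, gives
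\begin{equation}\label{decr}
\frac{d\log\ell}{ds}=\frac12-\frac54\bar w(0,s)+o(1),\qquad\frac{d\log\lambda_j}{d\sigma_j}=-\frac54+o(1)\quad(j\ge2).
\end{equation}
Both are at most $-\frac15$. Thus $\lambda_j^2\lesssim\delta^6+\tau\delta$ at all times. As $\tau$ is arbitrary,
\begin{equation}\label{lam}
\lambda_j^2=o(\delta)\ \text{ on }[s_0,S),\qquad\ell^2=o(\omega)\ \text{ on }[s_0,S-1].
\end{equation}

$\bullet$ \emph{No blow-up at $S$.} Let $t_S<T$ correspond to $S$. Suppose that $\liminf_{t\to t_S}\mu_j=0$, with $j$ minimal. By \eqref{rough}, $\mu_j^2\lesssim\delta(t_S-t)$. For $t$ close to $t_S$, apply Proposition \ref{prop:in}(a) at the scale $\frac12\sqrt{t_S-t}$ with $b=0$. It gives $(t_S-t)|\dot\mu_j|\le\frac14\mu_j$, so $\mu_j\ge c(t_S-t)^{1/4}$, a contradiction. Hence all scales are bounded below. By Lemma \ref{lem:bar}, $w$ is bounded and extends beyond $S$.

$\bullet$ \emph{The outer modes.} In $B_5$ we have $|v|\le\delta r^{-2}+\sum U_{\ell_j}$. For $K\ge3$ and $s\le S$, this and \eqref{lam} give $\Omega\subset B_{o(1)}$ and $m=o(\delta)$. For $s_0+1\le s\le S-1$, Proposition \ref{prop:in}(b) gives \eqref{wbd}. So $\int_\Omega v^2dy\lesssim\ell^2$ at these times, for a fixed $K$ independent of $s_0,\eta,\delta$. Hence $m=o(\omega)$ on $[s_0,S-1]$.

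For $s\le s_0+3$ we run the proof of Lemma \ref{lem:out} from time $s_0$, and we include the evolution of the bubbles in \eqref{data} in $v_2$. Its conclusions then hold with $\eta\delta$ in place of $N(s-3)$ and $o(\delta)$ in place of $m$. Since $\sup_{s\ge s_0}\|\bar w-1\|_4$ is small, \eqref{modes}, \eqref{Fest}, the bound $|\alpha_i|\lesssim\omega$ and a continuity argument give
\[
N\lesssim\omega,\qquad\|F\|_*\lesssim\Big(\sup_{s\ge s_0}\|\bar w-1\|_4+o(1)\Big)\omega\quad\text{on }[s_0,S-1].
\]
If $|\alpha_i|=\omega$ at such a time, then $(|\alpha_i|/\omega)_s\ge\frac14-C\|F\|_*/\omega>0$. For $s<s_0+1$, the last two components of $\Theta$ are constant multiples of $e^{s/4}$. This proves the claim on these components. Lemma \ref{lem:out} also gives $|v(5,s)|\lesssim\omega$ for $s\le S-1$ and, for any fixed $r_0>0$,
\begin{equation}\label{gout}
|g|\le C\eta\delta+o(\delta)\quad\text{for }r_0\le r\le5,\ s\le S.
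\end{equation}

$\bullet$ \emph{The inner unstable modes.} On all of $\R^6$,
\begin{equation}\label{phibd}
|\phi_j|\le\delta|z|^{-2}+C\lambda_j^2+\sum_{i>j}U_{\mu_i/\mu_j}\le\delta|z|^{-2}+o(\delta)(1+|z|^{-4}).
\end{equation}
Since $\|U_\mu\|_{L^2}^2=C\mu^2$, the first bound gives $\int\phi_j^2Y=o(\delta)$. The modification in \eqref{mod} adds $O(\ell_j^4)$ to \eqref{phieq}. Testing \eqref{phieq} with $Y$, which is orthogonal to $\Lambda U$, we get
\[
\mu_j^2\partial_ta_j=e_0a_j+o(\delta).
\]
This proves the claim on the first $k$ components.

$\bullet$ \emph{The remainder.} It remains to show that $r^2|g|\le\delta/2$. If no choice of small $\eta$ and then small $\delta$ works, there are counterexamples with $\eta\to0$ and with $\delta\to0$ as fast as we please. In this step $o(1)$ refers to such a sequence.

Choose arbitrary times in $[s_0,S]$, and let $\tau=\int\mu_j^{-2}dt$ vanish at these times. By \eqref{phieq}, \eqref{rough}, \eqref{phibd} and $|a_j|\le\eta\delta$, a subsequence of $\phi_j/\delta$ converges, locally uniformly for $z\ne0$, to a function as in Lemma \ref{lem:liou}(2). If the initial time stays at bounded distance, the limit vanishes there because $\eta\to0$, and we extend it by zero. The limit is therefore zero. Thus $\phi_j=o(\delta)$ on compact subsets of $\{z\ne0\}$, uniformly in time. By \eqref{rough}, \eqref{trap} and \eqref{lam},
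\[
\mu_j\dot\mu_j=o(\delta),\qquad U_{\ell_j}|g|=o(\delta)r^{-4}.
\]
The products of two different terms among $\bar w,U_{\ell_1},\dots,U_{\ell_k}$ are $O(\max\lambda_j^2)r^{-4}$. The motion of the $j$-th bubble creates an error $O(|\mu_j\dot\mu_j|)r^{-4}$. Hence in $B_1$
\[
|g_s-\cA g|\le C|g|+o(\delta)r^{-4}\le(Cr^2+o(1))\delta r^{-4}.
\]
Fix $r_0\le1$ with $Cr_0^2\le\frac12$. Since $-\cA r^{-2}\ge3r^{-4}$ in $B_1$, the function $\frac\delta2r^{-2}$ is a barrier for $\pm g$ in $B_{r_0}$. Together with \eqref{gout} and the initial bound, this gives $r^2|g|\le\delta/2$ in $B_5$, a contradiction.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:exist}]
$\bullet$ \emph{A solution trapped for all time.} From \eqref{data} and $\int\Lambda U\,Y=0$ we get $a_j(s_0)=q_j\int UY+O(\delta^2)$. Up to $O(\delta^2)$, the pair $(\alpha_0,\alpha_1)(s_0)$ is a linear function of $(q_{k+1},q_{k+2})$. This function is invertible, because $\langle\psi_1,h\rangle/\langle\psi_1,1\rangle<\langle\psi_2,h\rangle/\langle\psi_2,1\rangle$. So $\Theta(s_0)=Gq/(\eta\delta)+o(1)$ for a fixed invertible matrix $G$.

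Let $D=\{|Gq|_\infty\le2\eta\delta\}$. For $q\in D$, let $s^*(q)$ be the first time at which $|\Theta|_\infty\ge1$. By Proposition \ref{prop:trap}, the solution exists and is trapped before that time. Suppose that $s^*$ is finite on $D$. The crossing is transversal, also when it occurs at $s_0$, by the same computations. Hence $q\mapsto\Theta(s^*(q))$ is continuous and never zero. On $\partial D$ we have $s^*=s_0$, so this map has degree $\pm1$, which is impossible. Thus some $w$ is trapped on $[s_0,\infty)$. For this solution $N\lesssim\omega$, and $\lambda_j\to0$ by \eqref{decr}.

$\bullet$ \emph{Removing the modification when $\nu=1$.} We have $w(5,s)\le1-c/s+C\omega(s)\le1$ for all $s\ge s_0$, and $w(s_0)\le1$ for $r\ge5$. By the maximum principle, $w\le1$ for $r\ge5$. By \eqref{trap}, $w<2$ for $4\le r\le5$. So $w$ solves \eqref{ss}.

$\bullet$ \emph{Removing the modification when $\nu=0$.} Now $v=1-w$, and $o(1)$ refers to $s\to\infty$. By \eqref{decr}, $(\log\ell^2)_s\in[-0.6,-0.4]$ and $m\lesssim\ell^2$ for large $s$. Start from $N\lesssim e^{-s/4}$ and apply \eqref{Fest} and \eqref{modes} twice, integrating the equations for $\alpha_0,\alpha_1$ from $+\infty$. We get first $N\lesssim e^{-0.4s}$ and then $N\lesssim\ell^2$.

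Outside $\Omega$ we have $|F|\lesssim v_1^2+v_2^{4/3}$, and $\Omega$ shrinks to the origin. Therefore
\[
\langle F,1\rangle=f+o(\ell^2),\qquad\langle F,h\rangle=-12f+o(\ell^2),\qquad f(s):=(4\pi)^{-3}\int_\Omega F\,dy.
\]
We claim that $f\approx\ell^2$. For fixed large $R$ and small $\delta$, the annulus $\ell/R\le r\le R\ell$ lies in $\Omega$, and on it $F=w^2+2w-1\ge\frac12U_\ell^2$. By \eqref{wbd}, the rest of $\Omega$ contributes $O(\ell^2R^{-2})$. This proves the claim. Integrating the equations for the two modes from $+\infty$ and using $r^2=h+12$, we obtain
\begin{equation}\label{mom}
\begin{aligned}
\langle v,1\rangle&=-\int_s^\infty e^{s-\sigma}f\,d\sigma+o(\ell^2)\le-c\ell^2,\\
\langle v,r^2\rangle&=12\int_s^\infty(1-e^{s-\sigma})f\,d\sigma+o(\ell^2)\ge c\ell^2.
\end{aligned}
\end{equation}

By \eqref{data}, $v(s_0)$ is a sum of $k+3$ functions of one sign with disjoint supports. The largest bubble and the outermost term $\chi(\delta r)$ both have positive sign, so $v(s_0)$ changes sign at most $k+1$ times. The function $v$ solves a linear parabolic equation whose potential is bounded on compact time intervals. By the Sturm property for radial solutions \cite{CP}, applied on large balls, the number of sign changes does not increase.

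Suppose that $w(r_n,s_n)>2$ with $r_n\ge4$ and $s_n\to\infty$. Since $v\to0$ locally uniformly in $\{r\ge4\}$, we have $r_n\to\infty$. At time $s_n$, $v$ has at least $k-1$ sign changes in $(0,\ell)$, and $v(\ell)>0>v(r_n)$. So it changes sign exactly once in $(\ell,r_n)$, say at $r_*$. Thus $(r^2-r_*^2)v\le0$ on this interval. Its complement has $\gamma$-measure $o(1)$, and H\"older's inequality gives
\[
\langle v,r^2-r_*^2\rangle\le o(\ell^2)(1+r_*^2).
\]
This contradicts \eqref{mom}. Hence $w$ solves \eqref{ss} for all large $s$.

$\bullet$ \emph{End of the proof.} In both cases $u$ solves \eqref{eq} on some interval $[t_1,T)$. The datum \eqref{data} is smooth with compact support, and up to time $t_1$ the function $u$ solves a heat equation with bounded potential. So $u(t_1)\in H^1\cap L^\infty$, and we take it as $u_0$. Since $|w(\ell,s)|\approx\ell^{-2}\to\infty$, the blow-up at $T$ is of type II. By \eqref{trap} and $\lambda_j\to0$, the number of bubbles in Theorem \ref{thm:class} is $k$. Since $\|w-\bar w\|_{4/3}\lesssim\omega$, the alternative in Proposition \ref{prop:out} is the prescribed $\nu$.
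\end{proof}

\appendix
\section{The bubble decomposition}\label{app:A}
We use two results of Giga and Kohn. First, for times $t\ge T/4$,
\begin{equation}\label{GK}
\int^\infty\|w_s\|_2^2\,ds\le C,\qquad\int_s^{s+1}\big(\|\nabla w\|_2^2+\|w\|_3^3\big)d\sigma\le C.
\end{equation}
These bounds are uniform when the center $(0,T)$ is replaced by any $(x_0,T')$ with $T/2\le T'\le T$; see \cite{GK2} or \cite[Section 23]{QS}. Second, for $p\le p_S$ the bounded steady states of the self-similar equation are constant \cite{GK1}. For \eqref{ss} they are $0$ and $\pm1$.

\begin{proof}[Proof of Lemma \ref{lem:dec}]
Taking $T'=t_0+2R^2$ in \eqref{GK} gives
\begin{equation}\label{mor}
\int_{t_0-R^2}^{t_0+R^2}\int_{B_R(x_0)}|u|^3\le CR^2\quad\text{if }T/2\le t_0-R^2,\ t_0+2R^2\le T.
\end{equation}

$\bullet$ \emph{The pointwise bound} (compare \cite{MM}). Let $d=\min\{|x|,\sqrt{T-t},\sqrt{t-T/2}\}$, and suppose that $d^2|u|$ is unbounded. The doubling lemma \cite[Lemma 5.1]{PQS} gives points $(x_n,t_n)$ with the following properties, where $\rho_n=|u(x_n,t_n)|^{-1/2}$: we have $d(x_n,t_n)>2n\rho_n$, and $|u|\le4\rho_n^{-2}$ within parabolic distance $n\rho_n$. Rescaling by $\rho_n$ around these points, we obtain a nonzero entire limit. By radial symmetry it depends on only one space variable. So the integral of its cubed modulus over a cylinder of large radius $R$ is at least $cR^5$. This contradicts \eqref{mor}.

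$\bullet$ \emph{The limits.} By \eqref{GK} and interior estimates, every limit of $w(\cdot,s_n)$ on $\R^6\setminus\{0\}$ is a steady state lying in $H^1_{\rm loc}(\R^6)$. It is regular at the origin \cite{BrK}, hence bounded, hence $0$ or $\pm1$. By connectedness, $w\to\iota_0$ locally uniformly away from the origin.

Next let $t_n\to T$ and $\rho_n=o(\sqrt{T-t_n})$. A subsequence of $\rho_n^2u(\rho_nx,t_n+\rho_n^2t)$ converges in $C^{2,1}_{\rm loc}((\R^6\setminus\{0\})\times\R)$. Since
\[
w_s^2\,dy\,ds=\Big(u_t-\frac{\Lambda u}{2(T-t)}\Big)^2dx\,dt
\]
and $u_t^2\,dx\,dt$ is scale invariant, the limit $W$ is stationary. By \eqref{mor}, $W\in L^3$. Thus $V=r^2W$, as a function of $\log r$, solves $V''=4V-|V|V$ and lies in $L^3(\R)$. All orbits of this equation are constant or periodic except for the two homoclinic ones. So $W=0$ or $W=\pm U_\mu$.

$\bullet$ \emph{Counting the bubbles.} The function $r^2U_\mu$ crosses the level $3$ exactly twice, and transversally. By the previous step, for large $s$ the set $\{r\le1:r^2|w|\ge3\}$ is a finite union of intervals with transversal endpoints. They stay away from $r=1$ and, locally in time, from $r=0$. So their number $k$ and the signs of $w$ on them do not depend on $s$.

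Rescaling around any of these intervals produces a bubble, and this defines the scales. Their ratios tend to zero because a limit contains only one such interval. Suppose that the weighted error in the lemma stays away from zero at points $(r_n,s_n)$. Then $r_n\to0$. If $r_n$ is comparable to one of the scales, this contradicts the convergence just described. Otherwise rescaling at $r_n$ produces a further bubble, and hence a further interval, which is impossible. Finally we adjust the scales to obtain \eqref{orth}.
\end{proof}

\section{The type I background}\label{app:B}
Solutions as in Lemma \ref{lem:ref} are well known; see \cite{HV1,BK,QS}. We give a short proof.

\begin{proof}[Proof of Lemma \ref{lem:ref}]
Let $\bar u$ solve \eqref{eq} with datum $5+e^{-|x|^2}$, and let $T$ be its blow-up time. As in \cite{FM}, the function $J=\bar u_t-\frac12\bar u^2$ satisfies $J_t-\Delta J\ge2\bar uJ$ and $J(\cdot,0)\ge0$. Hence $J\ge0$ and $\bar w\le2$. The solution is radially decreasing, so $\bar w(0,s)=\|\bar w\|_{L^\infty}\ge1$ by comparison with the ODE. Lemma \ref{lem:dec} then shows that $\bar w\to1$ locally uniformly.

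The function $\psi=-\bar w_r/r>0$, regarded as a radial function on $\R^8$, solves $\psi_s=\cA\psi+2(\bar w-1)\psi$. The first Dirichlet eigenvalue of $-\cA$ on $B_R\subset\R^8$ tends to $0$ as $R\to\infty$. Comparison with its eigenfunction gives $\psi\ge c_\epsilon e^{-\epsilon s}$ on $B_1$ for every $\epsilon>0$. This excludes $\nu=0$ in Proposition \ref{prop:out}, applied with $\ell=0$. So $s(1-\bar w)\to h/8$ in $\|\cdot\|_{4/3}$. Since $h\ge4$ on $\{4\le r\le5\}$ and $\bar w$ is monotone, we get $1-\bar w(5,s)\ge c/s$.
\end{proof}

\end{document}
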